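# Spherical $t$-designs on $\mathbb S^2$ with $(2/\pi+o(1))t^2$ points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\varepsilon>0$, all sufficiently large $t$, and every $N\ge(2/\pi+\varepsilon)t^2$, there is a well-separated spherical $t$-design on $\mathbb S^2$ with exactly $N$ points. In particular, $t$-designs with $(t+1)^2$ points exist for all large $t$, as conjectured by Chen and Womersley. The best previously proved bound was $54t^2$.

## 1. Introduction

A finite set $X\subset\mathbb S^d$ is a *spherical $t$-design* if every polynomial of degree at most $t$ has the same average over $X$ as over $\mathbb S^d$. Let $\mathcal N(d,t)$ be the least size of such a set.

Delsarte, Goethals and Seidel [8] proved $\mathcal N(2,t)\ge t^2/4$. Yudin [14] raised the asymptotic constant to about $0.272$; see [5] for recent refinements. Bondarenko, Radchenko and Viazovska [2] proved that designs, even well-separated ones, exist for all $N\ge C_dt^d$. The best explicit bound on $\mathbb S^2$ is due to Xu and Xu [13], who proved $\mathcal N(2,t)\le54t^2$. They state that computer assistance gives $35t^2$, and they ask whether a constant at most $1$ can be reached for large $t$.

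That threshold comes from a conjecture of Chen and Womersley [4]: there is a $t$-design with exactly $(t+1)^2$ points, the dimension of the polynomial space. It has been verified by interval arithmetic for $t\le100$ in [3], and up to $t=160$ according to the survey [1]. Computations of Hardin and Sloane [9] suggest the stronger bound $(1/2+o(1))t^2$, at which the number of unknowns matches the number of equations.

**Theorem 1.** For every $\varepsilon>0$ there are $t_0$ and $c>0$ with the following property. If $t\ge t_0$ and
$$N\ge\Big(\frac2\pi+\varepsilon\Big)t^2,$$
then there is a spherical $t$-design on $\mathbb S^2$ with exactly $N$ points, whose pairwise distances are at least $cN^{-1/2}$.

Here $2/\pi=0.6366\ldots$.

**Corollary 2.** For all sufficiently large $t$ there is a $t$-design on $\mathbb S^2$ with exactly $(t+1)^2$ points. Moreover,
$$\mathcal N(2,t)\le\Big(\frac2\pi+o(1)\Big)t^2,\qquad \mathcal N(3,t)\le\Big(\frac1{2\pi}+o(1)\Big)t^3 .$$

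The bound on $\mathbb S^3$ follows from a known lifting [12]: regular $(t+1)$-gons on the Hopf fibres over a $\lfloor t/2\rfloor$-design on $\mathbb S^2$ form a $t$-design.

The proof uses compactness and gives no explicit $t_0$. It does not reach the Hardin–Sloane constant $1/2$. Nor does it address the finer prediction in [4] that the designs lie near extremal systems.

**Outline.** A square lattice with spacing just below $2\pi/t$ integrates all frequencies up to $t$. On the sphere this density corresponds to $t^2/\pi$ points.

- In Sections 3 and 4 we construct approximate designs of this density. The sphere carries no global lattice, and a single point defect would cause an error too large to correct. We avoid such defects by letting rows of points slide.
- In Sections 5 and 6 we find a vector field $v$ such that $\nabla P$ is stably determined by the values of $\nabla P$ and $\partial_v\nabla P$ at these points.
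- In Section 7 we split each point into two along $v$. The doubled configuration is nondegenerate, and it can be corrected to an exact design.

The final correction uses the degree argument of [2]. Planar configurations of sliding rows are known in physics as stacked-slider phases [15]. Section 3 is in the spirit of Gromov's h-principle, and its topology is that of the integral affine sphere with 24 focus-focus points [16].

## 2. Preliminaries

Fix $0<\sigma<\sigma_1<\sigma_2<\tau<1$. Consider any sequence $N\to\infty$, and put
$$h=\sqrt{8\pi/N},\qquad \mathcal P_\lambda=\{\text{polynomials on }\mathbb S^2\text{ of degree}\le2\pi\lambda/h\}.$$
We shall prove:

> **(∗)** There are a subsequence and a constant $c>0$ such that, for each $N$ in the subsequence, some $ch$-separated set of $N$ points averages $\mathcal P_\sigma$ exactly.

This implies Theorem 1. Indeed, with $\sigma=(1+\pi\varepsilon/2)^{-1/2}$, the hypothesis on $N$ says that $t\le2\pi\sigma/h$. A sequence of counterexamples for $t_0=k$ and $c=1/k$ would contradict (∗).

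Constants $C,c>0$ do not depend on $h$. Integrals and norms refer to the area measure $dA$, of total mass $4\pi$. We identify vectors with covectors, regard $\nabla P$ as an $\mathbb R^3$-valued polynomial, and write $D$ for componentwise differentiation along the sphere. The *spectrum* of a function on $\mathbb R^2$ is the support of its Fourier transform, taken with characters $e^{2\pi i\xi\cdot z}$.

**Localized kernels.** Let $\chi\in C_c^\infty[0,\infty)$ equal $1$ near $0$. Let $K_\chi$ be the operator multiplying spherical harmonics of degree $k$ by $\chi(hk/2\pi)$. Its kernel satisfies the standard bounds [7, §2.6], [11]
$$|D_x^mK_\chi(x,y)|\le C_{m,r}\,h^{-2-m}(1+d(x,y)/h)^{-r}\qquad(m,r\ge0).\tag{1}$$
By the Mehler–Heine formula, $h^2K_\chi(x,y)\to k_\chi(z)$ when $d(x,y)/h\to|z|$, where $\widehat{k_\chi}(\xi)=\chi(|\xi|)$.

Put
$$\omega(x,y)=(1+d(x,y)/h)^{-3},\qquad F^*(x)=\sup_y\omega(x,y)|F(y)|.$$
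For $F\in\mathcal P_1$, write $F=K_\chi F$ with $\chi=1$ on $[0,1]$. Then (1) and $\omega(x,y)\omega(y,z)\le\omega(x,z)$ give
$$h^m\|(D^mF)^*\|_1\le C_m\|F\|_1.\tag{2}$$
Also, $h^2\sum_{y\in Y}F^*(y)\le C\|F^*\|_1$ for every $ch$-separated set $Y$.

**Blow-ups.** A *blow-up at $p$* is a subsequential local limit in the charts $z\mapsto\exp_{p_h}(hz)$, where $p_h\to p$. Tangent planes near $p$ are identified by a smooth orthonormal frame.

Suppose $\deg F_h\le2\pi\sigma/h+O(1)$ and $F_h^*(p_h)\le C$. By (1), $F_h$ has a blow-up $F$ in $C^\infty_{\rm loc}$, and $|F(z)|\le C(1+|z|)^3$. Its spectrum lies in $\{|\xi|\le\sigma\}$, because $F=k_\chi*F$ whenever $\chi=1$ near $[0,\sigma]$.

## 3. A geometric structure on the sphere

A *lattice field* on an open set is a smooth family of lattices $L_p\subset T_p^*\mathbb S^2$ of covolume one. It is *closed* if its smooth local sections are closed 1-forms. The *systole* of a lattice is the length of its shortest nonzero vector. A lattice of covolume one with a primitive vector of length in $(\tau,1/\tau)$ has systole greater than $\tau$.

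**Proposition 3.** There are finitely many disjoint closed discs $Q\subset\mathbb S^2$, called *cells* (at least one), together with:

1. a closed lattice field $L$ of systole greater than $\tau$, defined on a neighbourhood of $\mathbb S^2\setminus\bigcup\operatorname{int}Q$;
2. for each cell, a smooth function $f_Q$ near $Q$ with $\tau<|df_Q|<1/\tau$, such that $df_Q$ is a primitive section of $L$ near $\partial Q$.

We first construct a field that need not be closed. Call a lattice *$\eta$-square* if it is the image of a unit square lattice under a symmetric matrix $S$ with $\det S=1$ and $\|S-I\|<\eta$. For small $\eta$, these lattices form a disc bundle over the circle of unit square lattices. In complex notation, a unit square lattice is encoded by the fourth power of any of its shortest vectors.

**Lemma 4.** For every small $\eta>0$ there are a lattice field $L$ on the complement of a finite nonempty set $\Sigma\subset\mathbb S^2$, and a finite open cover of $\mathbb S^2$ by sets of the following types.

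- **I.** $L$ is defined and closed, with systole greater than $\tau$.
- **II.** There is a smooth $f$ with $\big||df|-1\big|<\eta$ such that $df$ is primitive in $L$ off $\Sigma$. The sets of this type are pairwise disjoint.
- **III.** $L$ is defined and $\eta$-square.

*Proof.* On the half-plane $y>0$ put
$$f=\frac x2+\frac{y^2}2,\qquad g=2y\pm\frac{f^2}2 .$$
Then $df\wedge dg=dx\wedge dy$, so $a=df$ and $b=dg$ generate a closed lattice field $L_0$. In complex notation, $a=\frac12+iy$ and $b=2i\pm fa$. The map $z=b/a$ is a diffeomorphism onto the strip $0<\operatorname{Im}z<4$, and the two signs give opposite orientations. We have
$$|a|^2=\frac1{\operatorname{Im}z},\qquad|b|^2=\frac{|z|^2}{\operatorname{Im}z},\qquad|b-a|^2=\frac{|z-1|^2}{\operatorname{Im}z}.$$
Let $T$ be the preimage of the curvilinear triangle
$$\big\{0\le\operatorname{Re}z\le1,\ \ \tfrac12\le\operatorname{Im}z\le1,\ \ |z-\tfrac i2|\ge\tfrac12,\ \ |z-1-\tfrac i2|\ge\tfrac12\big\},$$
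whose corners are $i$, $1+i$ and $(1+i)/2$.

On $T$, the vectors $a_1=a$, $a_2=b$, $a_3=b-a$ have length at least $1$ and are the sides of a non-obtuse triangle. Hence $L_0$ has systole at least $1$ there. On the $j$th side of $T$ we have $|a_j|=1$. At each corner the two relevant $a_j$ are orthonormal.

Thus the numbers $a_j^4$ define a continuous map from $\partial T$ to the unit circle. The vector $a$ has winding number zero, and $a_j/a$ equals $1$, $z$ or $z-1$. Going counterclockwise in the $z$-plane, $\arg z$ and $\arg(z-1)$ each decrease by $\pi/4$ along their respective sides. So the map has degree $\pm1$. Choose the sign in $g$ to make the degree $+1$.

Remove from the sides small neighbourhoods of the corners, on whose closures $L_0$ is $\eta$-square. Thicken the three remaining arcs to disjoint thin curvilinear rectangles $R_j$, each with one long side inside $T$ and one outside. We may assume that $\big||a_j|-1\big|<\eta/2$ near $R_j$, and that $L_0$ is $\eta$-square on the short sides. Complete $a_j$ to a basis $(a_j,b_j)$, and near $R_j$ replace $L_0$ by
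$$\mathbb Za_j+\mathbb Z(b_j+\lambda a_j),\qquad\lambda\in\mathbb R/\mathbb Z .$$
At each point, the values of $\lambda$ giving an $\eta$-square lattice form an open arc around the value giving a rectangular lattice. We can therefore take $\lambda=0$ near the inner and short sides, and choose $\lambda$ along the outer side so that the lattice stays $\eta$-square. Extend $\lambda$ smoothly to a neighbourhood of $R_j$ with one interior point removed.

We now have a field near the disc $T\cup R_1\cup R_2\cup R_3$, with three punctures, and the disc is covered by sets of types I and II. Along its boundary the field is $\eta$-square, with winding number $+1$.

Shrink this model and transplant eight disjoint copies to $\mathbb S^2$ by nearly isometric area-preserving charts. Fields of unit square lattices are unit sections of the fourth tensor power of the tangent line bundle, whose Euler number is $8$. The winding numbers sum to $8$, so the field extends over the rest of the sphere as a smooth $\eta$-square field. ∎

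*Proof of Proposition 3.* Apply Lemma 4. In this proof, $C$ denotes absolute constants.

Take a sufficiently fine geodesic triangulation whose angles are bounded below by an absolute constant and whose edges avoid $\Sigma$. Assign to each triangle a member of the cover containing it, and hence a type. On a triangle of type III there are nearly isometric coordinates $(x,y)$ and a basis $(\alpha,\beta)$ of $L$ within $C\eta$ of $(dx,dy)$. Cut each such triangle along a median. Let $\Gamma$ be the resulting graph. We leave $L$ unchanged near the triangles of type I.

*Step 1: vertices.* Near each vertex not lying on a type I triangle, choose a closed lattice field with the same value as $L$ at the vertex. If the vertex lies on a type II triangle, choose this field to contain $df$. This is possible because $f$ can be completed to area-preserving coordinates.

On short segments of the incident edges, interpolate between this germ and $L$, keeping the section $df$ along the boundaries of type II triangles. The change along $\Gamma$ can be made arbitrarily small.

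*Step 2: periods.* Let $\Delta_1,\Delta_2$ be the halves of a type III triangle of diameter $r$. The periods $\oint_{\partial\Delta_1}\alpha$ and $\oint_{\partial\Delta_2}\beta$ are at most $C\eta r$ in absolute value. On the middle third of the median, change the tangential components of $\alpha$ and $\beta$ by at most $C\eta$ so that both periods vanish. Then change the normal components by at most $C\eta$ to restore covolume one.

*Step 3: edges.* Consider an edge not lying on a type I triangle. Take area-preserving coordinates $(s,u)$ in which the edge lies in $\{u=0\}$. Choose a map $\Psi$ into $\mathbb R^2$ whose differential along the edge is a positively oriented basis of the given field, and which near the endpoints is a primitive of the chosen germs. To obtain $\Psi$, integrate the tangential components, extend linearly in $u$, and glue in the primitives of the germs by a cutoff in $s$.

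Compose $\Psi$ with the inverse of
$$(s,u)\mapsto\Big(s,\int_0^u\det D\Psi(s,w)\,dw\Big).$$
This makes $\Psi$ area-preserving. It changes neither its differential along the edge nor its germs at the endpoints.

We obtain a closed lattice field near the union of $\Gamma$ and the type I triangles. If $\eta$ is small, its systole exceeds $\tau$ on a small neighbourhood of this set.

*Step 4: faces.* Each remaining face $\Delta$ carries a function $f_0$, namely $f$, $x$ or $y$, with $\big||df_0|-1\big|\le C\eta$. Near $\partial\Delta$, the new field has a primitive section $\gamma$ with zero period and $|\gamma-df_0|\le C\eta$.

A primitive of $\gamma-df_0$ is $C\eta$-Lipschitz on a thin collar of $\partial\Delta$, since the angles of $\Delta$ are bounded below. Extend it to $\Delta$ with the same Lipschitz constant, mollify, and use a cutoff to restore it near $\partial\Delta$. Adding $f_0$ gives a smooth function whose differential equals $\gamma$ near $\partial\Delta$ and has length within $C\eta$ of $1$ throughout.

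Take $C\eta<1-\tau$, and shrink these faces slightly to get the cells. ∎

## 4. Approximate designs with $N/2$ points

Fix the structure from Proposition 3. For a covector $a$ of length $\ell$, a *row set of type $a$* is a subset of the lines $\{a\cdot z\in z_0+\mathbb Z\}$, for some $z_0\in\mathbb R$, which meets each line in a full arithmetic progression of step $\ell$. The lines are $1/\ell$ apart, and the offsets of the progressions are arbitrary.

Define a class $\mathcal M(p)$ of subsets of $T_p\mathbb S^2$:

- If $p$ lies in a cell $Q$, it consists of all row sets of type $df_Q(p)$.
- Otherwise it consists of all translates of the lattice dual to $L_p$.

Each class is translation invariant. If $p_n\to p$ and $Y_n\in\mathcal M(p_n)$, then a subsequence of $Y_n$ converges locally to a member of $\mathcal M(p)$. At $\partial Q$ this uses the fact that $df_Q$ is primitive in $L$.

**Proposition 5.** Along a subsequence there are $ch$-separated sets $Y^+$ and $Y^-$, of sizes $\lceil N/2\rceil$ and $\lfloor N/2\rfloor$, with the following properties.

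(a) Every blow-up of $Y^+\cap Y^-$ at $p$ agrees, outside at most one line, with a member of $\mathcal M(p)$.

(b) Uniformly for $F\in\mathcal P_{\sigma_1}$,
$$\Big|h^2\sum_{y\in Y^\pm}F(y)-\int F\,dA\Big|\le o(h)\big(\|F\|_1+\|\nabla F\|_1\big).\tag{3}$$

*Proof. Step 1: lattice points.* Cover $\mathbb S^2\setminus\bigcup\operatorname{int}Q$ by finitely many small caps, with charts $\Psi_i$ whose differentials are bases of $L$. On overlaps,
$$\Psi_i=A_{ij}\Psi_j+c_{ij},\qquad A_{ij}\in GL_2(\mathbb Z).$$
The constants $c_{ij}$ satisfy two kinds of homogeneous linear equations with integer coefficients.

- On triple overlaps, $c_{ik}=A_{ij}c_{jk}+c_{ij}$.
- Along a chain of charts around $\partial Q$ we have $df_Q=m_i\cdot d\Psi_i$ with $m_i$ primitive integer vectors. The jumps $m_i\cdot c_{ij}$ between successive charts sum to zero, because $df_Q$ has zero period.

The real solutions of this system are spanned by its integer solutions. Hence $c_{ij}=hn_{ij}+e_{ij}$, where $(n_{ij})$ is an integer solution and $e_{ij}=O(h)$. With a subordinate partition of unity $(\zeta_k)$, put
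$$\Psi_i^h=\Psi_i-\sum_k\zeta_ke_{ik}.$$
Then $\Psi_i^h=A_{ij}\Psi_j^h+hn_{ij}$. So the conditions $\Psi_i^h\in h\mathbb Z^2$ define a single set $Y_0$ on a fixed neighbourhood of $\mathbb S^2\setminus\bigcup\operatorname{int}Q$.

After adding multiples of $h$, the functions $m_i\cdot\Psi_i^h$ glue around $\partial Q$ to a function equal to $f_Q+O(h)$. Extend it by a cutoff to a function $f_Q^h$ near $Q$, with $f_Q^h=f_Q+O(h)$ in $C^\infty$.

*Step 2: rows.* Call the curves $\{f_Q^h\in h\mathbb Z\}$ *rows*. Parametrize them by $s$, where $ds$ is arclength divided by $|df_Q^h|$. In a fixed collar of $\partial Q$, the set $Y_0$ lies on the rows, with $s$-gaps $h(1+O(h))$.

Consider the arcs in which the rows meet $\operatorname{int}Q$. On an arc contained in the collar, keep the points of $Y_0$. Every other arc has length at least $c$. On such an arc keep only the first and last points of $Y_0$, and fill the interval between them with equal $s$-gaps $h(1+O(h))$. Call the resulting set $Y$.

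The sphere is now covered by finitely many patches with coordinates $(s,f)$, which converge smoothly as $h\to0$, such that
$$dA=(1+O(h))\,ds\,df,\qquad Y=\{(s_{jk},hj)\},\qquad s_{j,k+1}-s_{jk}=h(1+O(h)).\tag{4}$$
In *row patches*, which cover the cells, $f=f_Q^h$. The other patches are *lattice patches*: they avoid the cells, have coordinates $\Psi_i^h$, and satisfy $s_{jk}=hk$. In particular, $Y$ is $ch$-separated and its blow-ups at $p$ belong to $\mathcal M(p)$.

*Step 3: the discrepancy.* Call a family of measures *bounded* if their variation on every ball of radius $h$ is $O(h^2)$. For a vector measure $B$, define $\langle\operatorname{div}B,F\rangle=-\int\nabla F\cdot dB$. Put $\nu=h^2\sum_{y\in Y}\delta_y$. We claim that
$$\nu-dA=h(\operatorname{div}B+b)\tag{5}$$
with $B$ and $b$ bounded, where every blow-up of $h^{-2}B$ has spectrum in $\{|\xi|>\tau\}$.

In a patch, let $u_j$ be the piecewise linear function with $u_j(s_{jk})=k$. Let $\psi(u)=\frac12-\{u\}$, so that $\psi'=\sum_k\delta_k-1$. Let $\mu_j$ be the measure $h\,ds$ on the row $f=hj$. Set
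$$B_0=\Big(\sum_j\psi(u_j(s))\,\mu_j\Big)\partial_s+\big(\psi(f/h)\,ds\,df\big)\,\partial_f .$$
Differentiating gives
$$h\operatorname{div}B_0=\nu-ds\,df+\sum_j(1-hu_j')\,\mu_j .$$
Since $1-hu_j'=O(h)$, this proves (5) in the patch. Sum over a partition of unity, absorbing the terms $\nabla\zeta\cdot B_0$ into $b$.

It remains to check the spectrum. In a blow-up, the first term of $B_0$ is $1$-periodic in $s$ with mean zero, so its frequencies satisfy $\xi\cdot\partial_s\in\mathbb Z\setminus\{0\}$. The frequencies of the second term are nonzero integer multiples of $df$. In a row patch $|\partial_s|=|df|\in(\tau,1/\tau)$, so all these frequencies have length greater than $\tau$. In a lattice patch they all lie in $L_p\setminus\{0\}$. The claim follows.

*Step 4: the number of points.* By (5), $|Y|=N/2+O(1/h)$. A fixed coordinate box inside a cell contains at least $c/h$ row segments of length at least $c$. Add or remove a bounded number of points on each segment and respace them evenly, to obtain a set $Y^-$ of size $\lfloor N/2\rfloor$. If $N$ is odd, obtain $Y^+$ in the same way by adding one more point to one segment. Otherwise let $Y^+=Y^-$.

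Both sets still satisfy (4), and hence (5) with measures $B^\pm,b^\pm$. Property (a) holds.

Let $K=K_\chi$, where $\chi=1$ on $[0,\sigma_2]$ and $\chi$ is supported in $[0,\tau]$. Then $\|KB^\pm\|_\infty\to0$. Otherwise a blow-up at points where $|KB^\pm|\ge c$ would contradict the spectral claim in Step 3. For $F\in\mathcal P_{\sigma_1}$ and small $h$, the operator $K$ fixes $F$ and $\nabla F$. Therefore
$$\int F\,(d\nu^\pm-dA)=h\int F\,Kb^\pm\,dA+o(h)\|\nabla F\|_1.$$

The functions $Kb^\pm$ are uniformly bounded. Along a subsequence they converge weak-$*$ in $L^\infty$, and the measures $b^\pm$ converge weakly to the same limits. The two limits coincide, because $b^+-b^-$ is supported on one row segment and has total variation $O(h)$. Call the common limit $b_\infty$. It has mean zero, because $h^2|Y^\pm|=4\pi+O(h^2)$. Since $W^{1,1}$ embeds compactly in $L^1$,
$$\int F\,(d\nu^\pm-dA)=h\int Fb_\infty\,dA+o(h)\|F\|_{W^{1,1}}.\tag{6}$$

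*Step 5: removing $b_\infty$.* Apply to both sets the time-$h$ flow $\Phi$ of a fixed smooth vector field $w$. We have $\Phi_*dA=(1-h\operatorname{div}w+O(h^2))\,dA$. Pushing (5) forward only translates the blow-ups of $h^{-2}B^\pm$. So the new sets satisfy (6) with $b_\infty-\operatorname{div}w$ in place of $b_\infty$.

Since $b_\infty$ has mean zero, there are smooth fields $w_n$ with $\|b_\infty-\operatorname{div}w_n\|_2\to0$. Also $\|F\|_2\le C\|F\|_{W^{1,1}}$. A diagonal choice of $h_n$ therefore gives (3). We can require $h_n\|w_n\|_{C^1}\to0$ as well. Then the maps $\Phi$ tend to the identity in $C^1$, which preserves separation and property (a). ∎

## 5. Uniqueness in the plane

In this section a *field* is a curl-free map $E:\mathbb R^2\to\mathbb R^2$ with spectrum in $\{|\xi|\le\sigma\}$ and $|E(z)|\le C(1+|z|)^3$. Call $v\in T_p\mathbb S^2$ *good at $p$* if, for every $Y\in\mathcal M(p)$, the only **bounded** field satisfying
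$$E=\partial_vE=0\quad\text{on }Y\tag{7}$$
is zero.

We use the following compactness argument several times. Take a sequence of nonzero bounded functions with uniformly bounded spectra. Normalize each to have supremum $1$, and translate it so that its modulus at $0$ is at least $1/2$. By Bernstein's inequality, a subsequence converges in $C^\infty_{\rm loc}$ to a nonzero bounded function.

Together with the closure property of the classes $\mathcal M(p)$, this shows that the good vectors form an **open** subset of $T\mathbb S^2$. We now show that they exist at every point.

**Lemma 6.** There is a good vector at every point of a cell.

*Proof.* Take coordinates $(x,y)$ with horizontal rows, and let $\ell=|df_Q(p)|\in(\sigma,1/\sigma)$. By Jensen's formula, a nonzero bounded function on $\mathbb R$ with spectrum in $[-\lambda,\lambda]$ cannot vanish on an arithmetic progression with density greater than $2\lambda$, counting multiplicity.

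First suppose that (7) holds with $v=(1,0)$. On each line, $E$ has double zeros of total density $2/\ell>2\sigma$, so $E$ vanishes on the lines. Then $\partial_yE_1=\partial_xE_2=0$ there too. In the vertical direction $E_1$ has zeros of density $2\ell>2\sigma$, so $E_1=0$. Thus $E$ is independent of $x$.

Fix $\eta$ with $0<4\eta<1/\ell-\sigma$. Let $m$ be a smooth, even, $1/\ell$-periodic function which is $0$ within distance $\eta$ of $\ell^{-1}\mathbb Z$ and $1$ at distance at least $2\eta$. The Fourier multiplier $m(\xi_1)$ acts as an absolutely convergent sum of horizontal translations by multiples of $\ell$. Call this operator $\mathsf m$. It preserves bounded solutions of (7).

Now take $v=(1,\theta)$. For all sufficiently small $\theta$, every bounded solution on every $Y\in\mathcal M(p)$ satisfies $\mathsf mE=0$. Otherwise the compactness argument, applied to $\mathsf mE$ as $\theta\to0$, would give a nonzero solution for $v=(1,0)$ with spectrum in $\{|\xi_1|\ge\eta\}$. Such a solution cannot be independent of $x$.

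Fix such a $\theta\ne0$. Since $\mathsf mE=0$, the spectrum of $E$ lies in $\{|\xi_1|\le2\eta\}$. Now simple zeros of density $1/\ell$ suffice, so both $E$ and $\partial_vE$ vanish on the whole lines. Hence $E=\partial_yE=0$ on the lines, and $E=0$. ∎

The lattice case needs an elementary inequality.

**Lemma 7.** Let $(a,b)$ be a basis of a planar lattice with systole at least $1$. Suppose that $O=xa+yb$ is at distance less than $1$ from each of $0,a,a+b,b$. Then $0<x,y<1$ and
$$\frac1{2.2}<\frac{y(1-y)}{x(1-x)}<2.2 .$$

*Proof.* The point $O$ is not a vertex, and any two vertices subtend an angle greater than $60^\circ$ at $O$. Hence $O$ is interior to the parallelogram. Let $\theta_1,\dots,\theta_4$ be the angles subtended by its sides in cyclic order, starting with $[0,a]$.

We claim that each $\theta_j<150^\circ$. By symmetry it suffices to treat $\theta_1$. The points $0$ and $a$ are at distance less than $1$ from both $O$ and $O-b$. By convexity they lie in the open unit disc centred at $O-b/|b|$, whose boundary passes through $O$. Consider the chords of this disc from $O$ through $0$ and through $a$. If $\theta_1\ge150^\circ$, they cut off adjacent arcs of total angle $360^\circ-2\theta_1\le60^\circ$. The convex hull of these arcs has diameter at most $1$, and this forces $|a|<1$, a contradiction.

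Comparing the areas of the four triangles with apex $O$ gives
$$\frac{y(1-y)}{x(1-x)}=\frac{\sin\theta_1\sin\theta_3}{\sin\theta_2\sin\theta_4}\le\frac{\sin^2s}{\sin^2s-\sin^2d},\qquad s=\frac{\theta_2+\theta_4}2,\quad d=\frac{|\theta_2-\theta_4|}2.$$
Here $d<\min(s-60^\circ,150^\circ-s)$. The function $\sin(s-60^\circ)/\sin s$ increases, and $\sin(150^\circ-s)/\sin s$ decreases. Hence
$$\frac{\sin d}{\sin s}\le\frac{\sin45^\circ}{\sin105^\circ}=\sqrt3-1 .$$
So the ratio is at most $1/(2\sqrt3-3)<2.2$. The lower bound follows by symmetry. ∎

**Lemma 8.** There is a good vector at every point outside the cells.

*Proof.* Rescale so that $L=L_p$ has systole $1$. The spectrum of $E$ is then a compact subset of the open unit disc $\mathbb D$.

Every planar lattice has an *obtuse superbase* [6]: generators $e_1,e_2,e_3$ with sum zero and $e_i\cdot e_j\le0$ for $i\ne j$. Selling's identity
$$\Big|\sum_i m_ie_i\Big|^2=\sum_{i<j}(-e_i\cdot e_j)(m_i-m_j)^2$$
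shows that the $e_i$ are shortest representatives of the three nonzero classes of $L/2L$.

Choose $v$ not orthogonal to any nonzero vector of $L$, with $(v\cdot e_1,v\cdot e_2,v\cdot e_3)$ close to $(1,2,-3)$. Since $9/4>2.2$, we can arrange that
$$(v\cdot e_i)^2/(v\cdot e_j)^2\notin[1/2.2,\ 2.2]\qquad(i\ne j).\tag{8}$$

**Claim.** Let $S=\{\xi_i\}$ be the intersection of $\mathbb D$ with a coset of $L$, and suppose $0\notin S$. Then the vectors $(\xi_i,(v\cdot\xi_i)\xi_i)\in\mathbb R^4$ are linearly independent.

Points of $S$ are distinct modulo $2L$, so $|S|\le4$. No $\xi\in S$ is a convex combination $\sum w_i\xi_i$ of the others, since that would give
$$\sum w_i|\xi_i|^2=|\xi|^2+\sum w_i|\xi_i-\xi|^2\ge1 .$$
In particular, no three points are collinear. Suppose that
$$\sum c_i\xi_i=0,\qquad\sum c_i(v\cdot\xi_i)\xi_i=0.$$

If $|S|\le3$, we can choose $k$ so that the $\xi_i$ with $i\ne k$ are linearly independent. The relation $\sum_{i\ne k}c_i\,v\cdot(\xi_i-\xi_k)\,\xi_i=0$ then shows that all $c_i$ vanish.

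If $|S|=4$, then $S$ spans a convex quadrilateral containing no other point of the coset. It is therefore a fundamental parallelogram, with sides $a,b$ which we choose so that $a\cdot b\ge0$. We have $a\cdot(b-a)<0$, since otherwise $|a+b|^2=|2a+(b-a)|^2\ge5$. Similarly $b\cdot(a-b)<0$. Selling's identity for the superbase $(a,-b,b-a)$ now shows that $\pm a$ and $\pm b$ are the only shortest vectors in their classes modulo $2L$. So, up to sign, $a$ and $b$ are two of the $e_i$.

Write $\xi_i=X_ia+Y_ib$, where $X_i\in\{-x,1-x\}$ and $Y_i\in\{-y,1-y\}$. Put $\gamma=\sum c_i$ and $\mu=\sum c_iX_iY_i$. The first relation says $\sum c_iX_i=\sum c_iY_i=0$. Since $X_i^2=(1-2x)X_i+x(1-x)$, and likewise for $Y_i$, the second relation becomes
$$(v\cdot a)\,x(1-x)\,\gamma+(v\cdot b)\,\mu=0,\qquad(v\cdot b)\,y(1-y)\,\gamma+(v\cdot a)\,\mu=0.$$
By (8) and Lemma 7, the determinant of this system is nonzero. So $(c_i)$ annihilates $1,X,Y,XY$, and hence is zero. This proves the claim.

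Now let $E$ be a bounded solution of (7), translated so that $Y$ is the dual lattice of $L$. Poisson summation gives, as distributions,
$$\sum_{\lambda\in L}\widehat E(\xi+\lambda)=0,\qquad\sum_{\lambda\in L}v\cdot(\xi+\lambda)\,\widehat E(\xi+\lambda)=0.$$
Near $0$ only one term is present, so $\widehat E=0$ there. Away from $0$, the curl condition gives $\widehat E=\xi\,u$ for a scalar distribution $u$. Near any nonzero point of $\mathbb D$, the two identities form a linear system for finitely many translates of $u$. By the claim, its matrix has a smooth local left inverse. Hence $u=0$. ∎

A good vector is nonzero, so good vectors cannot be chosen continuously on the whole sphere. The next lemma removes this obstacle: it is enough to be asymptotically good in one sector.

**Lemma 9.** Let $v_*$ be good at $p$, and let $Y\in\mathcal M(p)$. Let $W$ be an open sector with any vertex, and suppose that $v(z)\to v_*$ as $z\to\infty$ in $W$. If a field $E$, not necessarily bounded, satisfies
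$$E(y)=\partial_{v(y)}E(y)=0\qquad(y\in Y\cap W),$$
then $E=0$.

*Proof.* Let $\varphi$ be the Fourier transform of a smooth even probability density with small support. We may assume
$$\varphi(0)=1,\qquad\varphi\ge\tfrac12\ \text{ on }B(0,2),\qquad q:=\sup_{|x|\ge1}|\varphi(x)|<1.$$
For $z\in\mathbb R^2$, $\Lambda\ge1$ and an integer $m\ge1$, put
$$g(x)=\varphi\Big(\frac{x-z}{\Lambda m}\Big)^m .$$
The spectrum of $g$ lies in a disc of radius $C/\Lambda$, and $|\nabla g|\le Cg/\Lambda$ on $B(z,2\Lambda m)$.

We claim that for some $\Lambda$, whenever $B(z,2\Lambda m)\subset W$,
$$\sup_{\mathbb R^2}|gE|=\sup_{|x-z|\ge\Lambda m}|gE|.\tag{9}$$
Otherwise there are $\Lambda_n\to\infty$, $m_n$ and $z_n$ for which $|g_nE|$ has a positive maximum at some $x_n\in B(z_n,\Lambda_nm_n)$. Normalize $g_nE$, translate $x_n$ to the origin, and pass to a nonzero bounded limit $F$. Then:

- The spectrum of $F$ lies in $\{|\xi|\le\sigma\}$.
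- $F$ is curl-free, because $|\operatorname{curl}(g_nE)|\le C|g_nE|/\Lambda_n$ on $B(x_n,\Lambda_n)$.
- $F=\partial_{v_*}F=0$ on a member of $\mathcal M(p)$, because $g_nE$ inherits the vanishing conditions of $E$ and $B(x_n,\Lambda_n)\subset W$.

This contradicts the goodness of $v_*$, and proves (9).

Use one factor $\varphi$ to absorb the polynomial growth of $E$. Then (9) gives
$$|E(z)|\le Cq^{m-1}(1+|z|+\Lambda m)^3.$$
Far along any ray of $W$ from its vertex we may take $m=\lfloor c|z|\rfloor$. So $E$ decays exponentially along that ray.

On the line containing the ray, each component of $E$ is an entire function of exponential type with polynomial growth. A nonzero function $f$ of this kind satisfies $\int_{\mathbb R}\big|\log|f(r)|\big|(1+r^2)^{-1}dr<\infty$ [10, Chapter III]. Hence $E$ vanishes on every such ray, and by analyticity everywhere. ∎

## 6. A sampling inequality

Fix $\kappa>0$ with $\sigma+2\kappa<\sigma_1$.

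**Proposition 10.** There are polynomial tangent vector fields $v=v_h$, of degree at most $2\pi\kappa/h+2$ and with $|v|+h|Dv|\le C$, such that for all small $h$ and all $P\in\mathcal P_\sigma$,
$$h^2\sum_{y\in Y^+\cap Y^-}\big(|\nabla P(y)|+h|\partial_v\nabla P(y)|\big)\ge c\,\|\nabla P\|_1.\tag{10}$$

*Proof.* By Lemmas 6 and 8 and openness, every point has a neighbourhood on which the tangential projection of some fixed vector of $\mathbb R^3$ is good. Cut the sphere by finitely many great circles into sufficiently small regions. To each region assign a vector whose projection is good on the closure of that region. This defines a piecewise constant map $v_0:\mathbb S^2\to\mathbb R^3$.

Let $v$ be the tangential projection of $K_\chi v_0$, where $\chi$ is supported in $[0,\kappa]$. It has the stated degree, and the bounds on $v$ and $Dv$ follow from (1).

A blow-up of $v_0$ at $p$ is constant on each component of the complement of finitely many lines. Its values come from regions whose closures contain $p$, and one of the components contains a sector. The corresponding blow-up $v_\infty$ of $v$ is obtained by convolving with the Schwartz function $k_\chi$, which has integral one, and projecting to $T_p\mathbb S^2$. So in a narrower sector, $v_\infty$ tends at infinity to a vector that is good at $p$.

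Suppose that (10) fails. Then along a subsequence there are $E=\nabla P$ with
$$\|E\|_1=1,\qquad h^2\sum_{y\in Y^+\cap Y^-}\rho(y)\le\eta_h,\qquad\rho:=|E|+h|\partial_vE|,$$
where $0<\eta_h\to0$. Put $G(x)=\sum_{y\in Y^+\cap Y^-}\omega(x,y)\rho(y)$. By (2),
$$\int(E^*+G/\eta_h)\,dA\le C=C\int|E|\,dA .$$
Hence there is a point $p_h$ with
$$E^*(p_h)+G(p_h)/\eta_h\le C|E(p_h)|.$$
Here $E(p_h)\ne0$, because $E^*>0$.

Pass to a subsequence with $p_h\to p$, and blow up $E/|E(p_h)|$, $v$ and $Y^+\cap Y^-$ at $p_h$. The limit $E_\infty$ takes values in $T_p\mathbb S^2$, and it is curl-free because it is a limit of gradients. By Section 2 it is a field, with $|E_\infty(0)|=1$.

Since $G(p_h)/|E(p_h)|\to0$, both $E_\infty$ and $\partial_{v_\infty}E_\infty$ vanish on the limit set. By Proposition 5(a), this set agrees with a member of $\mathcal M(p)$ outside one line. Shrink the sector above so that it avoids this line. Lemma 9 now gives $E_\infty=0$, a contradiction. ∎

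## 7. Proof of Theorem 1

We prove (∗). Let $\delta>0$ be a small number, to be fixed below. The constants $C,c$ do not depend on $\delta$.

Let $\mathcal P_\sigma^0$ be the space of mean-zero polynomials in $\mathcal P_\sigma$. In the estimates below, $P\in\mathcal P_\sigma^0$, $E=\nabla P$ and $\|E\|_1=1$. By Poincaré's inequality, $\|P\|_1\le C$. All Taylor remainders are controlled by
$$M=E^*+h(DE)^*+h^2(D^2E)^*,$$
which satisfies $h^2\sum_{y\in Y^\pm}M(y)\le C$ by (2).

**Step 1: splitting the points.** With $v$ from Proposition 10, put
$$u=\frac h2\big((\operatorname{div}v)\,v+\nabla_vv\big),\qquad x^\pm(y)=\exp_y\!\big(h(\pm\delta v(y)+\delta^2u(y))\big)\quad(y\in Y^\pm).$$
The field $u$ is uniformly bounded. This defines $N$ points, counted with multiplicity, which do not depend on $P$. Taylor's formula gives
$$P(x^\pm(y))=P(y)\pm\delta F_1(y)+\delta^2F_2(y)+O(\delta^3hM(y)),$$
where
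$$F_1=h\,E\cdot v,\qquad F_2=h\,E\cdot u+\tfrac12h^2\,\nabla^2P(v,v).$$
For small $h$, both $F_j$ lie in $\mathcal P_{\sigma_1}$. By (2), $\|F_j\|_1\le Ch$ and $\|\nabla F_j\|_1\le C$. Integration by parts and the choice of $u$ give $\int F_2\,dA=0$.

Apply (3) to $P$, $F_1$ and $F_2$. The integrals of $F_1$ cancel between the two signs, so
$$\Big|h^2\sum_\pm\sum_{y\in Y^\pm}P(x^\pm(y))\Big|\le(C\delta^3+o(1))\,h.\tag{11}$$

For $y\in Y^+\cap Y^-$ we have
$$E(x^\pm(y))=E(y)\pm\delta h\,\partial_vE(y)+O(\delta^2M(y)).$$
Since $|a+b|+|a-b|\ge|a|+|b|$, inequality (10) gives
$$h^2\sum_\pm\sum_{y\in Y^\pm}|E(x^\pm(y))|\ge c\delta-C\delta^2.\tag{12}$$

**Step 2: separation.** For small $\delta$, each of the two families $x^\pm(Y^\pm)$ is $ch$-separated. So the pairs of points at distance less than $\delta^{5/4}h$ are disjoint. Push each such pair apart along a geodesic, keeping its midpoint fixed, until the distance is $\delta^{5/4}h$. The result is a $\delta^{5/4}h$-separated set $X$ of exactly $N$ points.

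For each pair, the sum of the two values of $P$ changes by $O(\delta^{5/2}hM)$, since the linear terms cancel. The values of $E$ change by $O(\delta^{5/4}M)$. So (11) and (12) give
$$\Big|h^2\sum_{x\in X}P(x)\Big|\le(C\delta^{5/2}+o(1))\,h,\qquad h^2\sum_{x\in X}|E(x)|\ge c\delta-C\delta^{5/4}.\tag{13}$$

**Step 3: the exact design.** For any $P\in\mathcal P_\sigma^0$ and $x\in X$, put
$$x(P)=\exp_x\!\Big(\delta^{4/3}h\,\frac{\nabla P(x)}{\sqrt{|\nabla P(x)|^2+\delta^4}}\Big).$$
These points depend continuously on $P$, and their pairwise distances are at least $(\delta^{5/4}-2\delta^{4/3})h$. By Taylor's formula,
$$P(x(P))\ge P(x)+\delta^{4/3}h\big(|E(x)|-\delta^2\big)-C\delta^{8/3}hM(y),$$
where $y\in Y^\pm$ is the point from which $x$ came. If $\|\nabla P\|_1=1$, summing and using (13) gives
$$h\sum_{x\in X}P(x(P))\ge c\delta^{7/3}-C\delta^{5/2}-o(1).\tag{14}$$
Fix $\delta$ so small that $c\delta^{7/3}>C\delta^{5/2}$ and $\delta^{5/4}>2\delta^{4/3}$. For all small $h$, the right side of (14) is then positive.

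Let $Z_x\in\mathcal P_\sigma^0$ represent evaluation at $x$ in the $L^2$ inner product. The map
$$\mathcal F(P)=\sum_{x\in X}Z_{x(P)}$$
is continuous on $\mathcal P_\sigma^0$. By (14), $\langle P,\mathcal F(P)\rangle>0$ on the boundary of the ball $\{\|\nabla P\|_1<1\}$. So $\mathcal F$ has Brouwer degree one on this ball, and it vanishes at some $P_0$.

Every polynomial in $\mathcal P_\sigma^0$ therefore sums to zero over the $N$ points $x(P_0)$. These points are separated by a fixed positive multiple of $h$. This proves (∗), and with it Theorem 1. ∎
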